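\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm0}{Theorem}
\newtheorem*{thm1}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{para}[thm]{}
\newtheorem{step}{Step}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bk}{\mathbb{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\porb}{\pi_1^{\mathrm{orb}}}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Lie}{Lie}
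\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\title{Characteristic varieties of arbitrary rank and orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Artal Bartolo, Cogolludo-Agust\'in and Matei, the first cohomology jump loci of rank one local systems on a smooth quasi-projective variety consist of pull-backs from orbicurves and isolated torsion points.

We extend this description to irreducible local systems of any rank $r$ over any algebraically closed field. Each component is either pulled back from an orbifold of dimension at most $r$, or it is an isolated point of a special kind. In characteristic zero such a point is integral and all its conjugates underlie variations of Hodge structure. In positive characteristic it has finite monodromy. The bound $r$ is optimal. The main tool is a Lefschetz theorem for any number of logarithmic one-forms.
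\end{abstract}

\maketitle

\section*{Introduction}

This paper studies how the first cohomology of local systems on a smooth complex quasi-projective variety $X$ is governed by the fibrations of $X$. In rank one there is a complete answer in terms of maps onto orbifold curves. We show that an answer of the same form holds in every rank, provided that the dimension of the orbifold is allowed to grow with the rank.

Fix an algebraically closed field $\bk$. We write $\Sigma_k(X,r)$ for the variety of irreducible $\bk$-local systems $L$ of rank $r$ such that $\dim H^1(X;L)\geq k$. Orbifold fibrations are defined in~\S\ref{sec-orb}. Our main result is the following.

\begin{thm0}\label{main}
Let $X$ be a smooth quasi-projective variety, let $r,k\geq1$, and let $V$ be an irreducible component of $\Sigma_k(X,r)$. Then at least one of the following holds.
\begin{enumerate}
\item\label{main-orb} There are an orbifold $Y_\varphi$ with infinite fundamental group and $\dim Y\leq r$, an orbifold fibration $f:X\dashrightarrow Y_\varphi$, and an irreducible component $W$ of $\Sigma_k(\porb(Y_\varphi),r)$ such that $V=f^*(W)$.
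\item\label{main-iso} $V=\{L\}$ is an isolated point. If $\bk$ has positive characteristic, $L$ has finite monodromy. If $\bk$ has characteristic zero, $L$ is defined over the ring of integers of a number field, its monodromy at infinity is quasi-unipotent, and under every complex embedding of that field it underlies a polarized complex variation of Hodge structure.
\end{enumerate}
The bound $\dim Y\leq r$ cannot be lowered for any $r$, $k$ and $\bk$.
\end{thm0}

For $r=1$ and $\bk=\bc$, a character as in~\eqref{main-iso} is torsion by Kronecker's theorem, and the map in~\eqref{main-orb} is a morphism by Remark~\ref{rem-curve}. This case is therefore the theorem which motivated the present work.

\begin{thm1}[Artal Bartolo, Cogolludo-Agust\'in, Matei~\cite{ACM}]
Over $\bc$, an irreducible component of $\Sigma_k(X,1)$ is either an isolated torsion point or the pull-back, by a surjective orbifold morphism, of a component of the $k$-th characteristic variety of an orbicurve.
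\end{thm1}

That theorem refines the work of Beauville~\cite{Be} and Arapura~\cite{Ar}. Its compact K\"ahler analogue is due to Delzant~\cite{Dz}, whose use of valuations we follow. Budur and Wang~\cite{BW} later proved that the rank one loci are unions of torsion translates of subtori in all degrees. A treatment of rank one loci over arbitrary fields is announced in~\cite{Liu}, and we claim no novelty for $r=1$. In higher rank the known structure theorems concern rank two. Papadima and Suciu~\cite{PS} described germs at the trivial representation. Tran~\cite{Tr} recently described the components for projective $X$, using the classification of Corlette and Simpson~\cite{CS}.

The proof of Theorem~\ref{main} has three parts. The first one is Theorem~\ref{thm-lef}, a Lefschetz theorem for a finite family of logarithmic forms with integral real periods and no common rational first integral. For one form such results go back to Simpson~\cite{Si2}; see \cite{CS,Ro,Liu} for the quasi-projective case. For several forms, Eyssidieux~\cite{Ey} and Bakker, Brunebarbe and Tsimerman~\cite{BBT} use versions which also require control of the forms on subvarieties. No such hypothesis is needed here.

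The second part bounds the dimension of the orbifold by means of pluriharmonic maps to buildings~\cite{GS,BDDM,DM}. The idea that an unbounded Zariski dense representation in an almost simple group should factor through a variety of dimension at most the rank is due to Zuo~\cite{Zuo}, Katzarkov~\cite{Ka} and Jost and Zuo~\cite{JZ}. It rests on the algebraicity of a foliation, a point which is questioned in~\cite[Remark~4.21]{DYK}, and we do not use those statements. Moreover, our monodromy groups may have a central torus. In that case no bound holds without a cohomological hypothesis, as a general character of an abelian variety shows. Lemma~\ref{lem-bounded} uses the non-vanishing of $H^1$ to make the local system descend together with all its classes.

The third part treats the integral isolated points. It adapts to jump loci the arguments of Simpson~\cite{Si1} for rigid local systems.

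Theorem~\ref{main} has two limitations. It gives no information on fibrations when $\dim X\leq r$, just as the rank one theorem gives none for curves. It also leaves open whether the points in~\eqref{main-iso} are of geometric origin.

In~\S\ref{sec-prelim} we fix the notation and prove two algebraic lemmas. Orbifold groups in arbitrary dimension are discussed in~\S\ref{sec-orb}. The Lefschetz theorem occupies~\S\ref{sec-lef}, and isolated points are studied in~\S\ref{sec-iso}. Theorem~\ref{main} is deduced in~\S\ref{sec-maps} from a statement about individual local systems. The examples in~\S\ref{sec-exam} show that the bound is optimal, even after finite covers, and that~\eqref{main-iso} is needed for local systems with infinite monodromy.

\section{Preliminaries}\label{sec-prelim}

Throughout, $X$ is a smooth connected complex quasi-projective variety, $G:=\pi_1(X)$, and $\tilde X$ is the universal cover. A local system $L$ is identified with its monodromy representation $\rho$. Local fields are non-archimedean, of any characteristic.

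\begin{dfn}
For a finitely generated group $\Gamma$, let $\cM(\Gamma,r)$ be the variety of isomorphism classes of irreducible representations $\Gamma\to\gl_r(\bk)$. The \emph{$k$-th characteristic variety of rank $r$} is the closed subset
\[
\Sigma_k(\Gamma,r):=\{L\in\cM(\Gamma,r)\mid \dim H^1(\Gamma;L)\geq k\}.
\]
Thus $\Sigma_k(X,r)=\Sigma_k(G,r)$. We call $L$ \emph{integral} if all the traces of $\rho$ are integral over the image of $\bz$ in $\bk$.
\end{dfn}

An epimorphism $G\to\Pi$ identifies $\cM(\Pi,r)$ with a closed subset of $\cM(G,r)$. It sends $\Sigma_k(\Pi,r)$ into $\Sigma_k(G,r)$, since inflation is injective on $H^1$.

A cocycle $\alpha:\Gamma\to L$ defines a representation
$\rho_\alpha:=\left(\begin{smallmatrix}\rho&\alpha\\0&1\end{smallmatrix}\right)$.
We set
\[
\Gamma_L:=\bigcap_\alpha\ker\rho_\alpha .
\]
This normal subgroup does not change under extension of the coefficient field. If $N\subset\Gamma_L$ is normal in $\Gamma$, then $L$ is a representation of $\Gamma/N$ and $H^1(\Gamma/N;L)=H^1(\Gamma;L)$.

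\begin{lem}\label{lem-local}
If $L$ is not integral, then it is defined over a finitely generated field which has an embedding in a local field for which $\rho$ is unbounded.
\end{lem}

\begin{proof}
Let $K_0$ be the field generated by the entries of $\rho$, and let $t$ be a non-integral trace. It suffices to arrange $|t|>1$. If $t$ is an algebraic number, complete $\bq(t)$ at a finite place where $|t|>1$. If $t$ is transcendental, send it to a transcendental element of absolute value $>1$ in $\bq_p$ or $\mathbb F_p((x))$. Local fields have infinite transcendence degree over their prime field, so the embedding extends to $K_0$ after a finite extension of the target.
\end{proof}

\begin{lem}\label{lem-bounded}
Let $L$ be an irreducible unbounded representation of a group $\Gamma$ over a local field $K$, with $H^1(\Gamma;L)\neq0$. Let $N\subset P$ be finitely generated normal subgroups of $\Gamma$ such that $\rho(N)$ is bounded and $P/N$ is abelian. Then $P\subset\Gamma_L$.
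\end{lem}

\begin{proof}
We first show that $N\subset\Gamma_L$. Fix a cocycle $\alpha$. Some $N$-stable lattice of $L$ contains the values of $\alpha$ on a finite generating set of $N$. Hence $\rho_\alpha(N)$ is bounded, and it spans an algebra $R$ which is a finitely generated $\cO_K$-module. Consider
\[
J:=\left\{v\in L\ \middle|\ \left(\begin{smallmatrix}0&v\\0&0\end{smallmatrix}\right)\in R\right\}.
\]
Since $\rho_\alpha(\Gamma)$ normalizes $R$, this is a $\Gamma$-stable finitely generated $\cO_K$-module. As $L$ is irreducible and unbounded, $J=0$. Therefore the algebra $KR$ acts faithfully on $L\oplus K$ through its diagonal blocks. This module is semisimple by Clifford's theorem, so $KR$ is a semisimple algebra. The extension defined by $\alpha$ thus splits over $N$.

It follows that $H^1(\Gamma;L)=H^1(\Gamma/N;L^N)$. Hence $L^N\neq0$, and $N$ acts trivially by irreducibility. Every cocycle restricts to a coboundary on $N$, which is now zero. So $N\subset\Gamma_L$.

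Suppose that $L^P=0$. The augmentation ideal of the commutative ring $K[P/N]$ is then not in the support of $L$, so $H^*(P/N;L)=0$. This gives $H^1(\Gamma/N;L)=0$, a contradiction. Hence $P$ acts trivially, and the first part of the proof applies to $P$.
\end{proof}

\section{Orbifold groups and fibrations}\label{sec-orb}

\begin{dfn}
An \emph{orbifold} $Y_\varphi$ is a smooth quasi-projective variety $Y$ with a positive integer $\varphi(D)$ for each prime divisor $D$, equal to $1$ except for finitely many divisors $D_1,\dots,D_s$. If $\mu_j$ denotes a meridian of $D_j$, its fundamental group is
\[
\porb(Y_\varphi):=\pi_1\Big(Y\setminus\bigcup D_j\Big)\Big/\big\langle\!\big\langle\mu_j^{\varphi(D_j)}\big\rangle\!\big\rangle .
\]
An \emph{orbifold fibration} $f:X\dashrightarrow Y_\varphi$ is a flat surjective morphism $f:X^\circ\to Y$ with connected general fiber, defined on an open set whose complement has codimension at least two, such that $\varphi(D)$ is the $\gcd$ of the multiplicities of $f^*D$ for every $D$.
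\end{dfn}

Note that $\pi_1(X^\circ)=G$. Let $N_f\subset G$ be the image of the fundamental group of a general fiber. It is finitely generated. The next statement is standard.

\begin{prop}\label{prop-exact}
The subgroup $N_f$ is normal and $G/N_f=\porb(Y_\varphi)$.
\end{prop}

\begin{proof}
Let $Y^0$ be the complement of a divisor such that $f$ is a locally trivial fibration over $Y^0$. The quotient of $\pi_1(f^{-1}Y^0)$ by the image of the group of the fiber is $\pi_1(Y^0)$. The group $G$ is obtained from $\pi_1(f^{-1}Y^0)$ by killing the meridians of the components of $f^*D$, for $D\subset Y\setminus Y^0$. By flatness each such component dominates $D$. If its multiplicity is $n$, its meridian is sent to a conjugate of $\mu_D^n$.
\end{proof}

\begin{rem}\label{rem-curve}
If $Y$ is a curve and $\porb(Y_\varphi)$ is infinite, then $f$ extends to a morphism $X\to Y$. Indeed, if $X\dashrightarrow\bar Y$ had a base point, a rational curve in a blow-up of $X$ would dominate $\bar Y$. Its trivial fundamental group would then have image of finite index in $G/N_f$. Finally, the non-empty fibers of $X\to\bar Y$ are divisors, so they meet $X^\circ$.
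\end{rem}

We will use Koll\'ar's Shafarevich map~\cite[Theorem~4.1]{Ko}. For a normal subgroup $H\subset G$, this is a dominant rational map on $X$ with connected general fiber and the following property. An irreducible closed subvariety through a very general point is contracted if and only if the fundamental group of its normalization has finite image in $G/H$.

\begin{prop}\label{prop-shaf}
Let $H\subset G$ be a normal subgroup, $X'\to X$ an \'etale morphism, and $X'\to Y'$ a morphism which is a locally trivial fibration with connected fiber $F$. If $\pi_1(F)$ maps into $H$, then there is an orbifold fibration $f:X\dashrightarrow Y_\varphi$ such that $\dim Y\leq\dim Y'$ and $N_f$ has finite image in $G/H$.
\end{prop}

\begin{proof}
Let $Z$ be the closure in $X$ of the image of a very general fiber $F$. The image of $\pi_1(F)$ has finite index in the fundamental group of the normalization of $Z$. So the Shafarevich map of $H$ contracts $Z$, and its target has dimension at most $\dim Y'$.

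Take projective models $\bar X$ and $\bar Y$ of its source and target. By flattening and resolution of singularities, we may assume that $\bar Y$ is smooth and that the closure of the graph is flat over $\bar Y$. This closure maps isomorphically onto $\bar X$ outside a subset of codimension at least two of $\bar X$. We obtain a flat morphism $X^\circ\to\bar Y$, and we let $Y$ be its image.
\end{proof}

\section{Logarithmic forms and a Lefschetz theorem}\label{sec-lef}

By Deligne's theory~\cite{De}, each $\lambda\in H^1(X;\br)$ is the class of $\re\eta_\lambda$ for a unique logarithmic $1$-form $\eta_\lambda$ with purely imaginary residues. The map $\lambda\mapsto\eta_\lambda$ is $\br$-linear and commutes with pull-backs. A \emph{first integral} of forms $\eta_1,\dots,\eta_m$ is a rational function whose differential lies in $\sum\bc(X)\eta_j$.

\begin{thm}\label{thm-lef}
Let $\chi=(\chi_1,\dots,\chi_m):G\to\br^m$ be a homomorphism with discrete image, let $\eta_j:=\eta_{\chi_j}$, and let $\tilde h:\tilde X\to\br^m$ be a primitive of $(\re\eta_1,\dots,\re\eta_m)$. Assume that every first integral of $\eta_1,\dots,\eta_m$ is constant. Then $\ker\chi$ is finitely generated, and $\tilde h$ has a non-empty connected fiber.
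\end{thm}

The proof is an index estimate in the manner of Andreotti and Frankel~\cite{AF}. The critical sets may be very degenerate, so we perturb repeatedly, using functions which come from larger and larger quotients of the Albanese variety. After choosing a basis of $\chi(G)$ we may assume that $\chi(G)=\bz^m$ and $m\geq1$. Then $\tilde h$ induces a map $h:X\to T:=(\br/\bz)^m$.

\begin{para}\textbf{Quotients.}
Let $\Alb X$ be the semi-abelian Albanese variety~\cite{Ii}. Its invariant holomorphic $1$-forms are the logarithmic $1$-forms of $X$. A \emph{quotient} is a group $A=\Alb X/B$, where $B$ is a connected algebraic subgroup. We write $a:X\to A$ for the induced map and $\Omega_A$ for the space of invariant holomorphic $1$-forms on $A$. Quotients correspond, through $A\mapsto H^1(A;\bq)$, to mixed Hodge substructures of $H^1(X;\bq)$~\cite[III, \S10]{De}. In particular there are countably many of them. If $\lambda\in H^1(A;\br)$, then $\eta_\lambda\in\Omega_A$.

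With a suitable choice of origins, $h$ is induced by a homomorphism $q:\Alb X\to T$. The group $q(B)$ is a subtorus, because $\re\eta_\lambda$ vanishes on $B$ exactly when $\lambda$ does, which is a rational condition. Hence the image $Q_A$ of $\Alb X$ in $A\times T$ is a closed subgroup. Set
\[
p_A:=(a,h):X\to Q_A .
\]
The covectors of $Q_A$ are the forms $\re(\zeta+\eta_\lambda)$ with $\zeta\in\Omega_A$ and $\lambda\in\sum\br\chi_j$. Their local primitives will be called \emph{linear functions}. They are pluriharmonic on $\Alb X$.
\end{para}

\begin{para}\textbf{Models.}
Let $X'\subset X$ be a dense Zariski open set, and let $\bar X$ be a smooth projective compactification of $X'$ with simple normal crossing boundary. The real oriented blow-up $\hat X$ of $\bar X$ along the boundary components is called a \emph{model built on $X'$}. It is a compact real analytic manifold with corners, with interior $X'$. Its charts replace each boundary coordinate $z_i$ by $(|z_i|,\arg z_i)$. Since the residues are purely imaginary, $h$ extends analytically to $\hat X$.

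The model is \emph{adapted to $A$} if $a$ extends to a morphism from $\bar X$ to a compactification of $A$. In that case $p_A$ extends to a proper analytic map $\hat p_A$ from an open subset of $\hat X$ to $Q_A$.

Let $\cE$ be the direct image on $X$ of the constant sheaf $\bq_{\tilde X}$. It is locally constant, and its restriction to $X'$ extends to $\hat X$. An open subset of $\hat X$ and its intersection with $X'$ have the same cohomology with coefficients in $\cE$.
\end{para}

\begin{para}\textbf{Blocks.}\label{par-block}
Let $\phi$ be a real analytic function on an open subset of a model. A point is \emph{critical} if it is critical for the restriction of $\phi$ to its corner stratum. For a compact set $C\subset\{\phi=t\}$ put
\[
M^i(\phi,C):=H^i\big(C;(R\Gamma_{\{\phi\leq t\}}\cE)|_C\big).
\]
The complex involved has zero stalk at the non-critical points of $\{\phi=t\}$. A \emph{block} is a compact subset $C$ of a level set which is open in the critical set. The groups $M^i(\phi,C)$ are its contribution to the change in the cohomology of $\{\phi>s\}$ when $s$ decreases through $t$. The block is \emph{essential} if $M^0(\phi,C)$ or $M^1(\phi,C)$ is non-zero.

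Suppose that the model is adapted to $A$ and that $\phi=\Phi\circ\hat p_A$. For $z$ in the domain of $\Phi$, let $C_z$ be the set of critical points in $\hat p_A^{-1}(z)$. Proper base change gives
\begin{equation}\label{eq-morse}
M^i(\phi,C_z)=\mathcal H^i\big(R\Gamma_{\{\Phi\leq\Phi(z)\}}\,Rp_{A*}(\cE|_{X'})\big)_z .
\end{equation}
So these groups depend only on $X'$. For $i\leq1$ they inject into the groups attached to any smaller Zariski open set. Indeed, the local cohomology of $\cE$ along a proper subvariety lies in degrees $\geq2$.
\end{para}

The following is a variant of the stability of critical groups~\cite{GM} which allows logarithmic poles.

\begin{lem}\label{lem-persist}
Let $C$ be an essential block of $\phi$. Let $\beta$ be either real analytic near $C$, or equal to $\log|g|$, where $g$ is holomorphic near the image of $C$ in $\bar X$ and its divisor is the restriction of an effective divisor supported on $\bar X\setminus X'$. Let $U$ be a neighborhood of $C$. Then for all small $\varepsilon>0$ the function $\phi_\varepsilon:=\phi+\varepsilon\beta$ has an essential block in $U\cap\{\beta>-\infty\}$.
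\end{lem}

\begin{proof}
Assume $\phi(C)=0$. Extend $\phi$ from a small compact neighborhood of $C$ to a smooth function on $\hat X$. By Sard's theorem, this can be done so that $C$ is the whole critical set in $\{|\phi|\leq\delta\}$ for some $\delta>0$. With $U_-:=\{\phi>-\delta\}$ and $U_+:=\{\phi>\delta\}$ we get
\[
M^i(\phi,C)=H^i(U_-,U_+;\cE).
\]
Extend $\beta$ as well, in the second case as the logarithm of the norm of a section defining the divisor. Subtracting a constant, assume $\beta\leq0$. Shrink $U$ so that it is open, relatively compact in $\{|\phi|<\delta\}$, and contained in the neighborhood where $\phi$ and $\beta$ were given.

Choose a vector field $v$ tangent to all strata with $v\phi>0$ on $\{|\phi|\leq\delta\}\setminus C$. The function $v\beta$ is bounded, because $v$ is tangent to the faces $|z_i|=0$. Hence, for small $\varepsilon$, we have $v\phi_\varepsilon>0$ on $\{|\phi|\leq\delta\}\setminus U$ wherever $\beta$ is finite.

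Consider the sets $U_+\cup\{\phi_\varepsilon>s\}$ as $s$ decreases from $\delta$ to $-\delta$. The first one is $U_+$. They change inside the compact set $\{\phi\leq\delta,\ \phi_\varepsilon\geq-\delta\}$, which lies in $\{|\phi|\leq\delta\}$. The points with $\phi=\delta$ contribute nothing, because the flow of $v$ increases both $\phi$ and $\phi_\varepsilon$ there. So the cohomology changes only at the blocks of $\phi_\varepsilon$ in $U$, and by analyticity these lie on finitely many levels. If none of them is essential, then
\[
H^i(U_+\cup\{\phi_\varepsilon>-\delta\},U_+;\cE)=0\qquad(i=0,1).
\]
Suppose that this happens along a sequence $\varepsilon\downarrow0$. These open sets increase, and their union agrees with $U_-$ on $X'$. The Milnor exact sequence gives $M^0(\phi,C)=M^1(\phi,C)=0$, a contradiction.
\end{proof}

Fix a complex subspace $E\subset\Lie(\Alb X)$, which will be chosen later.

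\begin{dfn}
A \emph{datum over $A=\Alb X/B$} consists of a model adapted to $A$, a real analytic function $\Phi$ on an open subset of a small ball in $Q_A$, and an essential block of $\Phi\circ\hat p_A$. We require that the Levi form of the pull-back of $\Phi$ to $\Alb X$ be non-negative on $E$ and positive on $E\setminus\Lie B$.
\end{dfn}

\begin{lem}\label{lem-generic}
Consider a datum over $A$ whose model is built on $X'$, and countably many models adapted to $A$ and built on open subsets of $X'$. After adding to $\Phi$ an arbitrarily small linear function, which can be chosen outside any given null set, there is a point $z$ such that $C_z$ is an essential block on each of these models.
\end{lem}

\begin{proof}
Include the model of the datum in the family. For each model, let $\Lambda\subset T^*Q_A$ be the set of pairs $(\hat p_A(x),\xi)$ such that $\hat p_A^*\xi$ vanishes at $x$ on the stratum through $x$. This set is subanalytic. It lies in the union of the conormal bundles of a stratification of $Q_A$ compatible with $\hat p_A$, so $\dim\Lambda\leq\dim Q_A$; see~\cite[\S8.3]{KS}.

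The critical set of $(\Phi+\ell)\circ\hat p_A$ projects onto the set of $z$ with $(z,d\Phi(z)+d\ell)\in\Lambda$. This set is a fiber of the map $(z,\xi)\mapsto\xi-d\Phi(z)$ on $\Lambda$. Hence, for almost every $\ell$, it is discrete for all the models at once.

By Fubini's theorem and Lemma~\ref{lem-persist}, we can choose such an $\ell$, small and outside the given null set, for which the original model still carries an essential block. This block has finite image in $Q_A$, so its part over some point $z$ is essential. That part is open and closed in $C_z$, so $C_z$ is essential. By~\ref{par-block} the same holds on the other models.
\end{proof}

We say that a datum is \emph{in general position at $z$} if its block is $C_z$ and, for each quotient $A'$ dominating $A$, the set $C_z$ is an essential block on some model adapted to both $A$ and $A'$. Since there are countably many quotients, Lemma~\ref{lem-generic} puts any datum in general position.

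\begin{lem}\label{lem-enlarge}
Consider a datum over $A$ in general position at $z$, and write $d\Phi(z)=\re(\zeta+\eta_\lambda)$ as above. Let $A'$ be the smallest quotient such that $H^1(A';\br)$ contains $H^1(A;\br)$ and $\lambda$. Then there is a datum over $A'$.
\end{lem}

\begin{proof}
Take a model adapted to $A$ and $A'$ on which $C_z$ is an essential block. We claim that $a':X\to A'$ extends near $C_z$, with values in $A'$, and takes finitely many values on $C_z$.

Let $x\in C_z$ have image $\bar x\in\bar X$. Let $D_i$, $i\in I$, be the boundary components through $\bar x$, and let $D_I^\circ$ be the stratum of $\bar x$. The form $\zeta$ is regular at $\bar x$. Evaluating $\re(\zeta+\eta_\lambda)$ on $\partial/\partial\arg z_i$, we see that $\lambda$ vanishes on the meridian of each $D_i$. The classes vanishing on these meridians form a mixed Hodge substructure containing $H^1(A;\bq)$, and hence containing $H^1(A';\bq)$. So all the forms of $\Omega_{A'}$ are regular at $\bar x$, and $a'$ extends there.

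Moreover, $\bar x$ lies in the algebraic subset of $D_I^\circ$ where $a$ takes the value prescribed by $z$ and the form $(\zeta+\eta_\lambda)|_{D_I^\circ}$ vanishes. Decompose this subset into finitely many smooth connected varieties. On each of them $a$ is constant, so $\zeta$ and $\eta_\lambda$ restrict to zero. The kernel of the restriction of $H^1(A';\bq)$ to such a variety is a mixed Hodge substructure whose real span contains $H^1(A;\br)$ and $\lambda$. It is therefore everything, and $a'$ is constant on that variety. This proves the claim.

Consequently, an open and closed part of $C_z$ on which $a'$ is constant is an essential block. It lies in a single fiber of $\hat p_{A'}$. Let $w$ be linear coordinates on $A'$ centered at its image, and apply Lemma~\ref{lem-persist} with $\beta=|w|^2$. The function $\Phi+\varepsilon|w|^2$, on a small ball of $Q_{A'}$, satisfies the required Levi condition.
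\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lef}]
We proceed in four steps.

\begin{step}
Reduction to the absence of essential blocks.
\end{step}

Fix a model $\hat X$ built on $X$, and consider the proper map $\hat X\times_T\br^m\to\br^m$. Choose $y\in\br^m$ which is a regular value on every stratum, and let $\psi(z):=-|z-y|^2$. Moving $y$ changes $\psi$ by an affine function. As in Lemma~\ref{lem-generic}, we may thus assume that the critical set of the pull-back of $\psi$ has discrete image in $\br^m$.

Suppose that no block $C_z$ with $z\neq y$ is essential. Then the restriction of sections of $\cE$ from $\hat X\times_T\br^m$ to the preimage of a small ball around $y$ is bijective. By the definition of $\cE$, the preimage of this ball under $\tilde h$ is non-empty and connected. By Ehresmann's theorem the same is true of $\tilde h^{-1}(y)$. The quotient of this fiber by $\ker\chi$ is the interior of a compact manifold with corners, so $\ker\chi$ is finitely generated and the theorem follows.

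From now on we assume that some $C_{z_0}$ with $z_0\neq y$ is essential, and we seek a contradiction.

\begin{step}
Choice of $E$ and of a maximal quotient.
\end{step}

Let $\Xi:=\sum\bc\eta_j$. The covector $d\psi(z_0)$ is the real part of a non-zero form in $\sum\br\eta_j$. Choose a complex hyperplane $\Xi_0\subset\Xi$ not containing this form, and let $E$ be the annihilator of $\Xi_0$.

The Levi form of $e^{\kappa\psi}\circ q$ on a vector $v$ depends only on $(\eta_j(v))_j$. For $v\in E$ this tuple ranges over a complex line on which $\partial\psi(z_0)$ is non-zero. So for large $\kappa$ the Levi form is non-negative on $E$ near $z_0$. Thus $e^{\kappa\psi}$ gives a datum over the trivial quotient, for which $Q_A=T$.

Restrict this datum to a small neighborhood of $z_0$ and put it in general position by a small perturbation. Its differential is then $\re\omega_0$, with $\omega_0\in(\sum\br\eta_j)\setminus\Xi_0$. By Lemma~\ref{lem-enlarge} there is a datum over a quotient $A$ with $\omega_0\in\Omega_A$. Among all such data, choose one with $\dim A$ maximal.

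\begin{step}
Moving the block over the smooth locus of $a$.
\end{step}

Let $Z$ be the Zariski closure of $a(X)$ in $A$. By generic smoothness there is an effective divisor $D$ on $A$, not containing $Z$, such that $Z^0:=Z\setminus D$ is smooth and every stratum of $\bar X$ is submersive over $Z^0$. Take a model built on $X'\setminus a^{-1}(D)$, adapted to $A$, which agrees with the given one over $Z^0$. By Lemma~\ref{lem-generic} we may assume that the datum lives on this model and that its block lies over one point.

If this point lies over $D$, apply Lemma~\ref{lem-persist} with $\beta=\log|g\circ a|$, where $g$ is a local equation of $D$. The Levi form is unchanged away from $D$. In all cases we obtain a datum whose function $\Phi$ is defined over $A\setminus D$.

Let $S\subset Q_A$ be the preimage of $Z^0$. It is a submanifold, and over $A\setminus D$ the map $\hat p_A$ takes its values in $S$. Let $S_0\subset S$ be the closed null set of critical values of this map to $S$ on the various strata. By Sard's theorem, for almost every linear $\ell$ the function $(\Phi+\ell)|_S$ is Morse and has no critical point in $S_0$. By Lemma~\ref{lem-generic} we may assume that $\Phi$ has these properties and that the datum is in general position at a point $z$.

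\begin{step}
The index at $z$ is at least two.
\end{step}

By Lemma~\ref{lem-enlarge} and the maximality of $A$, we have $d\Phi(z)=\re\zeta$ with $\zeta\in\Omega_A$. Since $C_z\neq\emptyset$ and the strata are submersive over $Z^0$, the form $\zeta$ vanishes on the tangent space of $Z^0$ at the image of $z$. So $z$ is a critical point of $\Phi|_S$, it is non-degenerate, and $z\notin S_0$. Near $z$ the map $\hat p_A$ is therefore a trivial fibration over $S$. If the Hessian of $\Phi|_S$ at $z$ has $\nu$ positive eigenvalues, then~\eqref{eq-morse} becomes
\[
M^i(\Phi\circ\hat p_A,C_z)=H^{i-\nu}(\hat p_A^{-1}(z);\cE).
\]
We will show that $\nu\geq2$, which contradicts the fact that $C_z$ is essential.

First, a basis of $\Xi$ is linearly independent over $\bc(X)$. Otherwise one of its elements would be $\sum g_j\omega_j$, where the $\omega_j$ are other elements of the basis and are independent over $\bc(X)$. Logarithmic forms are closed, so $\sum dg_j\wedge\omega_j=0$. By Cartan's lemma the $g_j$ are first integrals, hence constant, which is absurd.

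For a general $x\in X$, let $\mathcal F_x\subset\mathcal G_x\subset T_xX$ be the common kernels of $\Xi$ and of $\Xi_0$, respectively. We have just seen that $\omega_0\in\Omega_A$ is non-zero on $\mathcal G_x$, and its kernel there is $\mathcal F_x$. In particular $\dim Z>0$. Also $da$ is non-zero on $\mathcal F_x$, since otherwise all the rational functions on $Z$ would be first integrals. Hence $\dim da(\mathcal G_x)\geq2$. By semicontinuity, every tangent space of $Z^0$ meets the image of $E$ in $\Lie A$ in dimension at least two.

The preimage of $Z^0$ in $\Alb X$ is a complex manifold which submerses onto $S$. At a point over $z$, its tangent space thus contains a complex plane $E_0\subset E$ with $E_0\cap\Lie B=0$. Let $b$ be the Hessian of $\Phi$ on this manifold at that critical point. The Levi condition gives $b(v,v)+b(iv,iv)>0$ for $0\neq v\in E_0$. Every real hyperplane of $E_0$ contains a complex line, so $b$ is not negative semidefinite on any such hyperplane. Therefore $\nu\geq2$.
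\end{proof}

\section{Isolated points and Hodge structures}\label{sec-iso}

We need the following facts from the theory of tame harmonic bundles.

\begin{thm}[Mochizuki, Sabbah]\label{thm-moch}
Let $L$ be an irreducible complex local system on $X$ with quasi-unipotent monodromy at infinity.
\begin{enumerate}
\item $L$ has a tame pure imaginary pluriharmonic metric, unique up to a scalar. The residues of its Higgs field $\theta$ are nilpotent.
\item Write the flat connection as $\nabla^u+\theta+\theta^*$ with $\nabla^u$ unitary. For $|t|=1$, let $L_t$ be the local system of $\nabla^u+t\theta+\bar t\theta^*$. Then $\dim H^1(X;L_t)$ does not depend on $t$.
\end{enumerate}
\end{thm}

Existence and uniqueness in (1) are~\cite[Theorem~25.28]{Mo1}. The eigenvalues of the residues are purely imaginary, and they vanish because the eigenvalues of the local monodromy have modulus one. Part (2) is the strictness of the direct image to a point of the mixed twistor $D$-module obtained by $*$-extension across the boundary \cite{Sa,Mo2}; see also the survey~\cite[\S4]{Bak}. When the residues are nilpotent, this module specializes at every non-zero value of the twistor parameter to the full meromorphic extension of the corresponding flat bundle. The spaces $H^1(X;L_t)$ are thus fibers of one vector bundle.

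\begin{prop}\label{prop-iso}
An integral isolated point $L$ of $\Sigma_k(X,r)$ satisfies Theorem~\ref{main}\eqref{main-iso}.
\end{prop}

\begin{proof}
In characteristic $p$ the traces lie in $\bar{\mathbb F}_p$. So $L$ is defined over $\bar{\mathbb F}_p$, and it has finite monodromy because $G$ is finitely generated.

In characteristic zero, $L$ is defined over the ring of integers of a number field~\cite{Bass}. Since $\Sigma_k(X,r)$ is defined over $\bq$, all the conjugates of $L$ are isolated points, over any algebraically closed field of characteristic zero.

Complete the ring of integers at a prime, obtaining a ring $\cO$. Then $\rho$ extends continuously to the profinite completion $\hat G$, and so does every cocycle with values in $\cO^r$. Choose a finitely generated field over which $X$, a base point, a normal crossing compactification and its boundary components are defined. Its absolute Galois group acts continuously on $\hat G$. For $\sigma$ in this group, $(\rho\circ\sigma)|_G$ is absolutely irreducible, and its $H^1$ has the same dimension as that of $\rho$. It depends continuously on $\sigma$. As $L$ is isolated, $\rho\circ\sigma\cong\rho$ for all $\sigma$ in an open subgroup.

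If $\mu$ is a meridian of a boundary component, then $\sigma(\mu)$ is conjugate to $\mu^{c(\sigma)}$, where $c$ is the cyclotomic character. The finite set of eigenvalues of $\rho(\mu)$ is therefore stable under exponentiation by an open subgroup of $\hat\bz^\times$. So it consists of roots of unity, as in Grothendieck's monodromy theorem.

Now fix a complex embedding and apply Theorem~\ref{thm-moch}. For $t$ close to $1$, the $L_t$ form a continuous family in $\Sigma_k(X,r)$. Hence $L_t\cong L$ for some $t$ which is not a root of unity. The given metric is tame and pure imaginary for $L_t$ too. By uniqueness, the isomorphism can be taken unitary. It then preserves $\nabla^u$ and conjugates $\theta$ into $t\theta$. Its eigenbundles form a polarized complex variation of Hodge structure, as in~\cite[Lemma~4.1]{Si1}.
\end{proof}

\section{Local systems and orbifold maps}\label{sec-maps}

The key statement is the following. In rank one it corresponds to~\cite[Theorem~5.1]{ACM}.

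\begin{thm}\label{thm-pullback}
Let $L\in\Sigma_1(X,r)$ be non-integral, and let $\bG$ be the identity component of the Zariski closure of its monodromy. Then there are an orbifold fibration $f:X\dashrightarrow Y_\varphi$ with
\[
\dim Y\leq\rk\bG\leq r
\]
and a representation $L_Y$ of $\porb(Y_\varphi)$ such that $L=f^*L_Y$ and
\[
f^*:H^1(\porb(Y_\varphi);L_Y)\to H^1(X;L)
\]
is an isomorphism.
\end{thm}

Let us recall what we need about buildings. Let $\bG$ be a connected reductive group over a local field $K$, and let $\Delta$ be its enlarged Bruhat--Tits building. Its apartments are copies of $\br^n$, with $n\leq\rk\bG$. The group $\bG(K)$ acts on $\Delta$ with bounded stabilizers and discrete orbits. One has $\Delta/\bG(K)=\br^n/\tilde W$, where the extended affine Weyl group $\tilde W$ is a discrete group of isometries. The next result extends the work of Gromov and Schoen~\cite{GS}.

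\begin{thm}[{\cite{BDDM}, \cite[Theorems~A and~C]{DM}}]\label{thm-harm}
Let $\rho:G\to\bG(K)$ have Zariski dense image. There are a continuous $\rho$-equivariant map $u:\tilde X\to\Delta$, a connected finite \'etale cover $X'$ of a dense Zariski open subset of $X$, and logarithmic forms $\eta_1,\dots,\eta_n$ on $X'$ with purely imaginary residues, with the following property. Locally on the universal cover of $X'$, the map $u$ takes values in an apartment, and in a suitable chart $du=(\re\eta_1,\dots,\re\eta_n)$.
\end{thm}

Here $X'$ is the part of the spectral cover which lies over the complement of the branch locus and of a proper subvariety containing the singular set of $u$.

\begin{prop}\label{prop-fiber}
Let $\rho:G\to\gl_r(K)$ be absolutely irreducible, and let $\bG$ be the identity component of the Zariski closure of its image. There are an \'etale morphism $X'\to X$ and a morphism $X'\to Y'$, which is a locally trivial fibration with connected fiber $F$, such that:
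\begin{enumerate}
\item $\dim Y'\leq\rk\bG$;
\item the image $\Gamma$ of $\pi_1(X')$ is a normal subgroup of finite index of $G$;
\item the image $P$ of $\pi_1(F)$ in $G$ contains a finitely generated subgroup $N$, normal in $\Gamma$, such that $\rho(N)$ is bounded and $P/N$ is abelian.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\bG$ is reductive and defined over $K$. Apply Theorem~\ref{thm-harm} to the finite cover of $X$ on which $\rho$ takes values in $\bG(K)$. Shrinking $X'$ and taking a Galois closure, we may assume that $X'$ is Galois over an open subset of $X$. This gives (2), which is not affected by further shrinking.

Let $\tilde h$ be a primitive of $(\re\eta_j)_j$ on the universal cover of $X'$, and let $\chi:\pi_1(X')\to\br^n$ be its period homomorphism. Locally, the image of $u$ in $\br^n/\tilde W$ is the class of $\tilde h+c$ for a constant $c$. Suppose that $c$ and $c'$ both work on some open set. Since $\tilde W$ is countable and $\tilde h$ is analytic, $w(\tilde h+c)=\tilde h+c'$ identically for some $w\in\tilde W$. By connectedness one constant works everywhere, and we absorb it in $\tilde h$.

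This has two consequences. First, $u$ is constant on every connected subset of a fiber of $\tilde h$. Second, for any point $x$ the set $\tilde h(x)+\chi(\pi_1(X'))$ lies in one $\tilde W$-orbit, so $\chi$ has discrete image.

Let $R\subset\bc(X')$ be the field of first integrals of $\eta_1,\dots,\eta_n$. It is algebraically closed in $\bc(X')$ and has transcendence degree at most $n$. After shrinking $X'$, it defines a locally trivial fibration $X'\to Y'$ with connected fibers, and (1) holds.

The rational vector fields annihilated by the $\eta_j$ are $R$-linear derivations of $\bc(X')$ with common kernel $R$. Their common kernel in $\bc(X')\otimes_R\bar R$ is therefore $\bar R$. In other words, the forms have no non-constant first integral on the geometric generic fiber. The same then holds on a very general fiber $F$, since $F$ with its forms is obtained from that fiber by an isomorphism $\bar R\cong\bc$.

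Apply Theorem~\ref{thm-lef} to $F$. The kernel of $\chi$ on $\pi_1(F)$ is finitely generated and preserves a non-empty connected fiber of $\tilde h$ in $\tilde F$. The map $u$ is constant on this fiber, so the kernel fixes a point of $\Delta$. Its image in $\pi_1(X')$ is the intersection of two normal subgroups, namely $\ker\chi$ and the image of $\pi_1(F)$. Its image $N$ in $G$ thus satisfies (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-pullback}]
By Proposition~\ref{prop-exact}, it suffices to find $f$ with $\dim Y\leq\rk\bG$ and $N_f\subset G_L$. By Lemma~\ref{lem-local}, we may assume that $L$ is absolutely irreducible and unbounded over a local field $K$. Let $\Gamma$, $P$ and $N$ be as in Proposition~\ref{prop-fiber}. The group $P$ is finitely generated and normal in $\Gamma$.

By Clifford's theorem, $L|_\Gamma$ is a direct sum of irreducible representations $L_j$ which are conjugate under $G$. Since $\rho(\Gamma)$ is unbounded, all of them are unbounded. In particular $L^\Gamma=0$, so $H^1(G;L)$ injects into $H^1(\Gamma;L)$. Thus $H^1(\Gamma;L_j)\neq0$ for one $j$, and by conjugacy for every $j$.

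Lemma~\ref{lem-bounded} shows that $P$ acts trivially on each $L_j$ and that all the cocycles of $\Gamma$ with values in $L_j$ vanish on $P$. Hence $P\subset G_L$. Proposition~\ref{prop-shaf}, with $H=G_L$, gives an orbifold fibration $f$ such that $\dim Y\leq\rk\bG$ and $\rho(N_f)$ is finite. A second application of Lemma~\ref{lem-bounded}, now to $G$ and $N=P=N_f$, gives $N_f\subset G_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L$ be the generic point of $V$, seen as a representation over an algebraic closure of $\bk(V)$. If $L$ is integral, all the traces are constant on $V$. Irreducible representations are determined by their traces, so $V$ is a point, and Proposition~\ref{prop-iso} gives~\eqref{main-iso}.

Otherwise, apply Theorem~\ref{thm-pullback} to $L$ and set $\Pi:=\porb(Y_\varphi)$. This group is infinite because $L$ is non-integral. The closed set $f^*\Sigma_k(\Pi,r)$ contains the generic point of $V$, so
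\[
V\subset f^*\Sigma_k(\Pi,r)\subset\Sigma_k(X,r).
\]
Therefore $V$ is an irreducible component of $f^*\Sigma_k(\Pi,r)$, which is~\eqref{main-orb}. The optimality of the bound is shown in Example~\ref{ex-sym}.
\end{proof}

\begin{cor}
Fix $X$, $r$ and $\bk$. There are finitely many orbifold fibrations of $X$, with targets of dimension at most $r$, such that every $L\in\Sigma_1(X,r)$ outside a finite set is pulled back by one of them, together with the whole of $H^1(X;L)$. The exceptional local systems are as in Theorem~\ref{main}\eqref{main-iso}.
\end{cor}

\begin{proof}
The varieties $\Sigma_k(X,r)$ are empty for large $k$, so they have finitely many components in all. Given $L$, take $k=\dim H^1(X;L)$ and apply Theorem~\ref{main} to a component of $\Sigma_k(X,r)$ through $L$. In case~\eqref{main-orb}, inflation is injective and its source has dimension at least $k$, so it is bijective.
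\end{proof}

\section{Examples}\label{sec-exam}

\begin{example}\label{ex-sym}
The bound in Theorem~\ref{main} is optimal for all $r$, $k$ and $\bk$. Let $C$ be a smooth curve of Euler characteristic $-k$, and let $\Gamma:=\pi_1(C)$. Let $Z$ be a simply connected smooth projective variety with a free action of the symmetric group $S_r$; such varieties exist by a classical construction of Serre. Put $X:=(C^r\times Z)/S_r$, so that $G=\Gamma^r\rtimes S_r$. For even $k$ we can take $X$ projective.

For a character $\xi\neq1$ of $\Gamma$, let $L_\xi$ be the representation induced from the character $\xi\boxtimes1$ of $\Gamma\times(\Gamma^{r-1}\rtimes S_{r-1})$. Its restriction to $\Gamma^r$ is a sum of $r$ distinct characters which are permuted transitively, so it is irreducible. By Shapiro's lemma and the K\"unneth formula, $H^1(X;L_\xi)=H^1(C;\xi)$, which has dimension $k$.

Let $V$ be a component of $\Sigma_k(X,r)$ containing this irreducible family, and suppose that $V=f^*(W)$. Consider a component of the preimage in $C^r\times Z$ of a general fiber of $f$. All the $L_\xi$ are trivial on it. Its $r$ projections to $C$ are then constant, since a non-constant one would have image of finite index on fundamental groups. Hence $\dim Y\geq r$.
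\end{example}

\begin{example}
The previous local systems split, on a finite cover, into pull-backs from curves. This does not happen in general. Let $r\geq2$ and $\bk=\bc$. Let $B$ be the space of tuples $(x_0,\dots,x_r)$ of distinct points of $\bc$ with $x_0=0$ and $x_1=1$. Let $p:X\to B$ be the family with fiber $\bc\setminus\{x_0,\dots,x_r\}$, so that $\dim X=r$. Let $\xi_\mu$ be the rank one local system defined by $\prod(z-x_i)^{-\mu}$, and put
\[
\mathcal H_\mu:=R^1p_*\xi_\mu,\qquad L_\mu:=\xi_\mu\otimes p^*\mathcal H_\mu^\vee .
\]
For general $\mu$, the hypergeometric local system $\mathcal H_\mu$ is irreducible of rank $r$. The Leray spectral sequence gives $H^1(X;L_\mu)=H^0(B;\End\mathcal H_\mu)=\bc$.

Take $\mu$ irrational with $1<(r+1)\mu<2$. The projective monodromy of $\mathcal H_\mu$ then has an equivariant \'etale period map from $\tilde B$ to a ball~\cite{DMo}. Suppose that $L_\mu$ has finite monodromy on a smooth algebraic curve mapping non-trivially to $X$. Bounded holomorphic functions on algebraic curves are constant, so this curve dominates a fiber of $p$. But $\xi_\mu$ has infinite order on that fiber, a contradiction. Thus a component containing the general $L_\mu$ is not pulled back from dimension less than $r$, even after a finite cover of $X$.
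\end{example}

\begin{example}
In characteristic zero, the conclusion of Theorem~\ref{main}\eqref{main-iso} cannot be replaced by finiteness of the monodromy. Let $g\geq2$, and let $X$ be the universal principally polarized abelian variety of dimension $g$ with level three structure. Then $G=\bz^{2g}\rtimes\Gamma$, with $\Gamma$ of finite index in $\operatorname{Sp}_{2g}(\bz)$. Let $L$ be the standard representation, of rank $r=2g$. The projection to $\bz^{2g}$ is a cocycle, so $k:=\dim H^1(X;L)$ is positive and $G_L$ is trivial.

We have $H^1(\Gamma;\End L)=0$ by the vanishing theorem for lattices of higher rank~\cite[Chapter~IX]{Ma}, and $\Hom_\Gamma(L,\End L)=0$ by Zariski density. Hence $H^1(G;\End L)=0$, and $L$ is an isolated point of $\Sigma_k(X,r)$.

If $\{L\}=f^*(W)$ with $W$ a component of $\Sigma_k(\porb(Y_\varphi),r)$, then $N_f\subset G_L$ is trivial. A general fiber of $f$ then lifts to the Siegel space, which is a bounded domain. So it lies in one abelian variety, where it must be a point. Therefore $\dim Y=g(g+3)/2>r$, and $L$ does not satisfy Theorem~\ref{main}\eqref{main-orb}.
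\end{example}

\begin{thebibliography}{99}

\bibitem{AF} A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959).

\bibitem{Ar} D.~Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem{ACM} E.~Artal Bartolo, J.I.~Cogolludo-Agust\'in and D.~Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. \textbf{17} (2013), 273--309.

\bibitem{Bak} B.~Bakker, \emph{Non-abelian Hodge theory for non-proper varieties and the linear Shafarevich conjecture}, arXiv:2603.23467.

\bibitem{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, arXiv:2408.16441.

\bibitem{Bass} H.~Bass, \emph{Groups of integral representation type}, Pacific J. Math. \textbf{86} (1980).

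\bibitem{Be} A.~Beauville, \emph{Annulation du $H^1$ pour les fibr\'es en droites plats}, Lecture Notes in Math. 1507, Springer, 1992.

\bibitem{BDDM} D.~Brotbek, G.~Daskalopoulos, Y.~Deng and C.~Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.

\bibitem{BW} N.~Budur and B.~Wang, \emph{Cohomology jump loci of quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008).

\bibitem{De} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem{DMo} P.~Deligne and G.D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem{Dz} T.~Delzant, \emph{Trees, valuations and the Green--Lazarsfeld set}, Geom. Funct. Anal. \textbf{18} (2008).

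\bibitem{DM} Y.~Deng and C.~Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.

\bibitem{DYK} Y.~Deng, K.~Yamanoi and L.~Katzarkov, \emph{Reductive Shafarevich conjecture}, arXiv:2306.03070.

\bibitem{Ey} P.~Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. \textbf{156} (2004).

\bibitem{GM} D.~Gromoll and W.~Meyer, \emph{On differentiable functions with isolated critical points}, Topology \textbf{8} (1969).

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem{Ii} S.~Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo \textbf{23} (1976).

\bibitem{JZ} J.~Jost and K.~Zuo, \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. \textbf{47} (1997).

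\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Ka} L.~Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.

\bibitem{Ko} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).

\bibitem{Liu} Yuan Liu, \emph{A Lefschetz alternative for real characters on smooth quasi-projective varieties}, arXiv:2611.11195.

\bibitem{Ma} G.A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Mo1} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II}, Mem. Amer. Math. Soc. \textbf{185} (2007).

\bibitem{Mo2} T.~Mochizuki, \emph{Mixed twistor $D$-modules}, Lecture Notes in Math. 2125, Springer, 2015.

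\bibitem{PS} S.~Papadima and A.~Suciu, \emph{Rank two topological and infinitesimal embedded jump loci of quasi-projective manifolds}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem{Ro} V.~Rogov, \emph{The Bieri--Neumann--Strebel sets of quasi-projective groups}, arXiv:2408.06250.

\bibitem{Sa} C.~Sabbah, \emph{Polarizable twistor $D$-modules}, Ast\'erisque \textbf{300} (2005).

\bibitem{Si1} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{Si2} C.~Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. \textbf{87} (1993).

\bibitem{Tr} Q.-A.~Tran, \emph{Rank two cohomology jump loci on projective varieties}, arXiv:2610.36251.

\bibitem{Zuo} K.~Zuo, \emph{Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds}, Invent. Math. \textbf{118} (1994).

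\end{thebibliography}

\end{document}
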